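\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\tA}{\tilde{A}}
\newcommand{\tB}{\tilde{B}}
\newcommand{\tG}{\tilde{\Gamma}}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
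\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Theta symbols and the dihedral case of Serre's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be an imaginary quadratic field in which $p$ does not split. We prove that every dihedral mod $p$ Galois representation of $K$ is attached to a Hecke eigenclass in the cohomology of a Bianchi group, and that its induced $p$-adic lifts are pro-modular. The same holds over any number field containing a CM field whose $p$-adic places have even degree. The classes come from the Poincar\'e bundle of a CM abelian variety with supersingular reduction, on which a congruence subgroup of $\SL_2(K)$ acts modulo each power of $p$.
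\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be an imaginary quadratic field and $p$ a prime. The analogue for $K$ of Serre's modularity conjecture asks for an arrow
\begin{equation}\label{arrow}
\left\{\begin{array}{c}\text{irreducible}\\ \bar\rho\colon G_K\to\GL_2(\Fb)\end{array}\right\}
\longrightarrow
\left\{\begin{array}{c}\text{Hecke eigensystems in the mod $p$ cohomology}\\ \text{of congruence subgroups of $\GL_2(K)$}\end{array}\right\}
\end{equation}
that matches traces of Frobenius with Hecke eigenvalues. The simplest $\bar\rho$ are the \emph{dihedral} ones, by which we mean those that are irreducible and induced from a character of a quadratic extension $L/K$. Over $\Q$, the odd dihedral representations are accounted for by Hecke's theta series. Over $K$, theta series are in general not cohomological, and even the dihedral case has remained open.

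We settle this case whenever $p$ is inert or ramified in $K$. In fact, we allow $K$ to be any number field satisfying
\begin{equation}\tag{H}\label{H}
\text{$K$ contains a CM field $K_0$ all of whose $p$-adic completions have even degree over $\Q_p$.}
\end{equation}
Such a field need not be CM, or Galois over $\Q$. Write $[K:\Q]=2r$. Our results are as follows; the precise statements are Theorems \ref{serre} and \ref{promod}.

\begin{thm}
Every dihedral $\bar\rho\colon G_K\to\GL_2(\Fb)$ is attached to a Hecke eigenclass for $\GL_2$ over $K$, in degree $r$ and with coefficients in a Serre weight. For odd $p$, the level may be taken to be the prime-to-$p$ Artin conductor of $\bar\rho$.
\end{thm}

\begin{thm}
Let $\mu$ be a $p$-adic character of a quadratic extension of $K$ whose induction $\rho$ is residually irreducible. Then $\rho$ is pro-modular: modulo each power of $p$, its eigensystem factors through the Hecke algebra of a cohomology group with torsion coefficients and fixed tame level.
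\end{thm}

Hypothesis \eqref{H} is essential to the method, and we prove nothing about a prime that splits in an imaginary quadratic field $K$. We also do not determine the Serre weight.

\subsection{Background on the conjecture}

The arrow \eqref{arrow} and its inverse were explored numerically by Elstrodt, Grunewald and Mennicke \cite{EGM}, Figueiredo \cite{Fig} and Torrey \cite{Tor}; see \cite[\S11]{Sen} for a survey. Scholze \cite{Sch} attached Galois representations to eigenclasses over CM fields.

The known general cases of \eqref{arrow} come from cohomological cusp forms in characteristic zero. One can apply base change to the theorem of Khare and Wintenberger \cite{KW}, or induce an algebraic Hecke character when $L$ is a CM field. One can also use the modularity of elliptic curves, established in increasing generality in \cite{AKT,CN,OAI}. In particular, Allen, Khare and Thorne \cite{AKT} treat many representations valued in $\GL_2(\F_p)$ for $p\le5$.

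If $K$ is imaginary quadratic and $L$ is not CM, then the infinity type of every algebraic Hecke character of $L$ is lifted from $K$. Its automorphic induction is then a twist of a form of ``weight one'', which contributes nothing to Betti cohomology. Over $\Q$, one would raise the weight by multiplying by an Eisenstein series. Over $K$ there is no such product, and the introduction to \cite{AKT} singles out the lack of any method for finding congruences between weight one and cohomology. The second theorem, applied to characters of finite order, supplies such congruences for residually irreducible dihedral forms, with torsion classes in the role of cohomological cusp forms. Torsion classes can also be produced by the Smith theory of Treumann and Venkatesh \cite{TV}, but this uses an automorphism of order $p$ and so bears on quadratic extensions only when $p=2$.

\subsection{Our approach}

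Let $B$ be an abelian variety with complex multiplication by $L$, and let $\cP$ be the Poincar\'e bundle on $A=B\times B^\vee$. Hypothesis \eqref{H} lets us choose $B$ with supersingular reduction at $p$.

\subsubsection{Construction of the symbol}

In characteristic zero, the pair $(A,\cP)$ carries an action of the torus $L^\times$ up to isogeny. In characteristic $p$ it also carries an action of $\SL_2(K)$, and a congruence subgroup of the latter still acts modulo $p^n$. Taken over the tower of prime-to-$p$ isogenies, the cohomology of $\cP$ is the Weil representation of the quadratic space $L$. The cusps $0$ and $\infty$ correspond to the two factors of $A$. A suitable cohomology class becomes trivial near the subvariety attached to each cusp, and comparing two trivializations at a torsion point gives a modular symbol modulo $p^n$.

\subsubsection{Nonvanishing}

The value of this symbol on the path $\{0,\infty\}$ involves only the torus, so it is the reduction of a number that does not depend on $n$. We identify this number with an absolutely convergent Hecke $L$-value of $L$, divided by a period. It is therefore nonzero modulo $p^n$ for large $n$, and its Euler product reveals the Hecke eigenvalues. Since $n$ is at our disposal, we need no result on the nonvanishing of $L$-values modulo $p$.

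\subsubsection{Relation to other constructions}

The class that computes the $L$-value is a form of the equivariant Eisenstein--Kronecker class of Kings and Sprang \cite{KS}; see also Bergeron, Charollois and Garc\'ia \cite{BCG}. Proposition \ref{period} is close to a special case of their formulas, though we prove it directly. Cocycles that are characterized by their poles on the square of a group scheme, and then specialized at a torsion point, appear in motivic cohomology in work of Sharifi and Venkatesh \cite{SV}. The Heisenberg action on an isogeny tower is due to Mumford \cite{Mum2}. Supersingular endomorphisms were related to mod $p$ eigensystems by Serre \cite{Ser}, and their persistence on reductions of a CM lift was studied by Gross \cite{Gro}. What is new here is that these endomorphisms impose modular symbol relations on the $L$-values.

\subsection{An outline}

Section \ref{prelim} fixes the groups and recalls the Weil representation. In Section \ref{poincare}, we realize this representation on the cohomology of the Poincar\'e bundle modulo $p^n$. In Section \ref{symbol}, we construct the symbol and compute its periods. In Section \ref{hecke}, we transfer it to $\GL_2$ and prove the two theorems.

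\section{Preliminaries on arithmetic groups and the Weil representation}\label{prelim}

From now on, $K$ satisfies \eqref{H} and has degree $d=2r$. We fix a quadratic extension $L/K$, with conjugation $\sigma$, norm $\Nm$, trace $\Tr$ and quadratic character $\eta$. We define the Hecke modules in \S\ref{coh}, choose characters and level structures in \S\ref{levels}, and recall the local theory of theta series in \S\ref{weil}.

\subsection{Cohomology and Hecke operators}\label{coh}

Let $\A$ be the ring of finite adeles of $K$ away from $p$, let $\hat\cO\subset\A$ be its maximal compact subring, and set $\A_L=\A\otimes_KL$ and $G=\GL_2(\A)$. For compact open subgroups $U\subset G$ and $U_p\subset\GL_2(\cO_K\otimes\Z_p)$ and a smooth $U_p$-module $V$, put
$$H^i(UU_p,V)=H^i\bigl(\GL_2(K)\cap U_p,\ \mathrm{Maps}(G/U,V)\bigr).$$
This is a finite direct sum of cohomology groups of congruence subgroups. For $V=\Z/p^n$, it is finite and dual to $H_i(\GL_2(K)\cap U_p,(\Z/p^n)[G/U])$. A double coset $\coprod g_iU$ acts on $\Z[G/U]$ by $[gU]\mapsto\sum[gg_iU]$, and on cohomology by the adjoint.

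For an ideal $\fn$ prime to $p$, let $U_1(\fn)\subset\GL_2(\hat\cO)$ consist of the matrices with bottom row $(0,1)$ modulo $\fn$. At this level, the ring $\T=\Z[T_v,S_v: v\nmid\fn p]$ acts through the double cosets of $\diag(\varpi_v,1)$ and $\diag(\varpi_v,\varpi_v)$. A two-dimensional representation $\rho$ of $G_K$ unramified outside $\fn p$ defines a ring homomorphism $a_\rho$ on $\T$ by
$$a_\rho(T_v)=\operatorname{tr}\rho(\Frob_v),\qquad a_\rho(S_v)=q_v^{-1}\det\rho(\Frob_v).$$
Here $q_v$ is the order of the residue field and $\Frob_v$ is the arithmetic Frobenius, which we match with uniformizers in class field theory. We write $\varepsilon$ for the $p$-adic cyclotomic character.

\subsection{Characters and level structures}\label{levels}

Identify $\C$ with an algebraic closure of $W(\Fb)[1/p]$. We let $\cO\subset\C$ be the ring of integers of a finite extension of $W(\Fb)[1/p]$ containing the eighth roots of unity. It will be enlarged finitely many times.

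By \eqref{H}, there is a CM type of $K_0$ that contains exactly half of the embeddings inducing each $p$-adic place. Indeed, this is automatic at a place fixed by complex conjugation, and for a conjugate pair of places we choose half of the embeddings at one and the conjugates of the remaining half at the other. Let $\Phi$ be the set of the $d$ embeddings of $L$ lying over this type, and write $t^\Phi=\prod_{\tau\in\Phi}\tau(t)$.

If $t\in\cO_L^\times$, then all conjugates of $t^\Phi$ have absolute value $1$. Hence $t^\Phi$ is a root of unity, and it is $1$ if $t\equiv1\bmod p^2$. We may therefore fix a character $\xi$ of the fractional ideals of $L$ prime to $p$ with $\xi((t))=t^{-4\Phi}$ for $t\equiv1\bmod p^2$. It defines a $p$-adic character of $G_L$ unramified outside $p$.

Until Theorem \ref{promod}, we fix a character $\nu$ of $G_L$ of finite order and set
\begin{equation}\label{special}
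\chi=\xi\nu,\qquad \rho=\Ind_{G_L}^{G_K}(\varepsilon\chi).
\end{equation}
We assume that $\bar\rho$ is irreducible, and we let $\fn$ be the prime-to-$p$ Artin conductor of $\rho$. Choose any $a\ge2$ such that $\nu$ is trivial on $\Delta_p=1+p^a(\cO_L\otimes\Z_p)$, and put
$$\Delta=L^\times\cap\Delta_p,\qquad\Delta_K=K^\times\cap\Nm\Delta_p.$$
Regarded as a smooth character $\A_L^\times\to\cO^\times$, the character $\chi$ satisfies
\begin{equation}\label{chi}
\chi(t)=t^{-4\Phi}\qquad(t\in\Delta).
\end{equation}

Let $\cG$ be the algebraic group over $K$ of pairs $(g,t)\in\GL_2\times\mathrm{Res}_{L/K}\mathbb G_m$ with $\det g=\Nm t$. It is the semidirect product of $\SL_2$ and the torus of elements $h(t)=(\diag(\Nm t,1),t)$. The $h(t)$ with $\Nm t=1$ are central. Write $\cO_{K,(p)}=\cO_K\otimes\Z_{(p)}$. Let $\Gamma(m)$ be the kernel of reduction modulo $p^m$ on $\SL_2(\cO_{K,(p)})$, and set
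$$\tG_m=\Gamma(m)\rtimes h(\Delta)\subset\cG(K),\qquad\Gamma_m=\Gamma(m)\rtimes\diag(\Delta_K,1)\subset\GL_2(K).$$
Then $\Gamma_m=\GL_2(K)\cap U_{p,m}$, where $U_{p,m}$ is the group of $g\in\GL_2(\cO_K\otimes\Z_p)$ with $\det g\in\Nm\Delta_p$ and $g\equiv\diag(\det g,1)\bmod p^m$. Put $u(b)=\smat{1&b\\0&1}$ and $u^-(b)=\smat{1&0\\b&1}$.

\begin{lemma}\label{groups}
Let $j\ge2$.
\begin{enumerate}
\item[a.] The group generated by the $u(b)$ and $u^-(b)$ with $b\in p^j\cO_{K,(p)}$ contains $\Gamma(2j)$.
\item[b.] The commutator subgroup of $\Gamma(j)$ contains $\Gamma(4j+2)$.
\item[c.] We have $\Delta_K\cap\Nm\A_L^\times=\Nm\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $\smat{s&b\\c&*}$ of $\SL_2$ with $s$ a unit equals $u^-(c/s)\diag(s,s^{-1})u(b/s)$. Applied to $u(p^j)u^-(c)$, this shows that the group in part a contains $\diag(s,s^{-1})$ for all $s\equiv1\bmod p^{2j}$. Applied to an element of $\Gamma(2j)$, it then gives part a. The commutator of $\diag(s,s^{-1})$ and $u(b)$ is $u((s^2-1)b)$, and similarly for $u^-$. Taking $s=1+p^j$ and using part a gives part b.

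An element of the left side of part c is a norm at every place, so is a global norm by Hasse's theorem. Weak approximation for the norm one torus lets us choose a preimage in $\Delta$.
\end{proof}

\subsection{The Weil representation}\label{weil}

For a ring $R$, let $\cS(R)$ be the module of locally constant, compactly supported functions $\A_L\to R$. Let $\psi$ be an additive character of $\A$ whose local components are all nontrivial and almost all of conductor zero. A particular $\psi$ will be chosen in \S\ref{scheme}. The Weil representation $\omega$ of $\cG(\A)$ on $\cS(\C)$ is given by \cite[\S1]{JL}
\begin{align*}
\omega(u(b))\phi(x)&=\psi(b\Nm x)\phi(x),&\omega(\diag(s,s^{-1}))\phi(x)&=\eta(s)|s|\phi(sx),\\
\omega\smat{0&1\\-1&0}\phi&=\gamma_\psi\hat\phi,&\omega(h(t))\phi(x)&=\phi(tx).
\end{align*}
Here $\gamma_\psi^8=1$, and $\hat\phi$ is the self-dual Fourier transform for $\psi(\Tr(xy^\sigma))$. These operators preserve $\cS(\cO)$, as $\cO^\times$ contains the square roots of all integers prime to $p$. They normalize the Heisenberg operators
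$$\varrho(y,z)\phi(x)=\psi(\Tr(xy^\sigma))\,\phi(x-z)\qquad(y,z\in\A_L).$$
More precisely, for $g\in\SL_2(\A)$ and a column vector $\mathbf v=(y,z)$, we have
\begin{equation}\label{normalize}
\omega(g)\varrho(\mathbf v)\omega(g)^{-1}\in\cO^\times\cdot\varrho(g\mathbf v).
\end{equation}

Set $\omega_\chi(g,t)=\chi(t)\omega(g,t)$. Let $G^+$ be the image of $\cG(\A)$ in $G$, an open normal subgroup. For $\phi\in\cS(\C)$, define a function on $G$ supported on $G^+$ by
$$W_\phi(g)=\int_{\Nm t=\det g}\bigl(\omega_\chi(g,t)\phi\bigr)(1)\,dt.$$
The Haar measures on $G$ and on the norm one group $\A_L^1$ are chosen so that compact open subgroups have rational volume. Let $\cW$ be the span of the right translates of the $W_\phi$.

\begin{proposition}[Jacquet--Langlands, Casselman]\label{JL}
The space $\cW$ is the Whittaker model of the irreducible representation $\bigotimes'_{v\nmid p\infty}\pi(\chi_v)\otimes|\det|^{-1/2}$, where $\pi(\chi_v)$ is the local automorphic induction. Its $U_1(\fn)$-invariants form a line. A generator $W^{\mathrm{new}}$ satisfies $TW^{\mathrm{new}}=a_\rho(T)W^{\mathrm{new}}$ for $T\in\T$, and
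\begin{equation}\label{euler}
\sum_{s\in\A^\times/\hat\cO^\times}W^{\mathrm{new}}(\diag(s,1))\ne0.
\end{equation}
\end{proposition}

\begin{proof}
These are local statements: see \cite[\S3]{JL} for split places, \cite[Theorems 4.6 and 4.7]{JL} for the others, and \cite{Cas} for the new vector. By \eqref{chi}, we have $|\chi(\varpi_w)|=q_w^{-2}$ for every $w\nmid p$, so the principal series at split places are irreducible. The twist by $|\det|^{-1/2}$ and the normalization of $T_v$ together account for the factor $\varepsilon$ in \eqref{special}. The sum \eqref{euler} is the zeta integral of the new vector. It is a nonzero multiple of the absolutely convergent product $\prod_w(1-\chi(\varpi_w))^{-1}$, taken over the $w\nmid p$ at which $\chi$ is unramified.
\end{proof}

We will use the $\cG(\A)$-stable submodule
$$\cS^0=\{\phi\in\cS(\cO):(\omega(g)\phi)(0)=0\text{ for all }g\in\SL_2(\A)\},$$
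always equipped with the action $\omega_\chi$. Its elements vanish at $0$ and have integral $0$.

\begin{lemma}\label{S0}
The translates of the $W_\phi$ with $\phi\in\cS^0$ span $\cW$.
\end{lemma}

\begin{proof}
Since $\bar\rho$ is irreducible, $\chi\ne\chi\circ\sigma$, so $\chi(t_0)\ne1$ for some $t_0\in\A_L^1$. As $h(t_0)$ is central, $\phi'=\phi-\omega(h(t_0))\phi$ lies in $\cS^0$ for every $\phi\in\cS(\cO)$. Moreover, $W_{\phi'}=(1-\chi(t_0)^{-1})W_\phi$.
\end{proof}

\section{The Poincar\'e bundle}\label{poincare}

In \S\ref{scheme}, we introduce an abelian scheme whose special fiber has an action of $\cG(K)$ up to isogeny. We identify the cohomology of its Poincar\'e bundle with $\cS(R)$ in \S\ref{gysin}. In \S\ref{auts}, we lift the action of $\tG_m$ modulo $p^n$ and compare it with $\omega$.

\subsection{A CM abelian scheme with supersingular reduction}\label{scheme}

Identify $L\otimes\R$ with $\C^d$ by $\Phi$. Since $\Phi$ is lifted from a CM field, $\C^d/p^a\cO_L$ is an abelian variety with complex multiplication. After enlarging $\cO$, it is the complex fiber of an abelian scheme $B$ over $\cO$ with an action of $\cO_L$. By the Shimura--Taniyama formula \cite{Tat} and our choice of $\Phi$, all slopes of the special fiber $B_s$ are $1/2$. Thus $B_s$ is isogenous to a power of a supersingular elliptic curve.

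\begin{lemma}
There is an isogeny $\lambda\colon B_s\to B_s^\vee$ with $\lambda^\vee=-\lambda$ and $\lambda\circ t=(t^\sigma)^\vee\circ\lambda$ for all $t\in\cO_L$.
\end{lemma}

\begin{proof}
Let $\ell\ne p$ be a prime. By supersingularity, the Weil pairing identifies $\Hom(B_s,B_s^\vee)\otimes\Q_\ell$ with the space of all bilinear forms on $V_\ell B_s=L\otimes\Q_\ell$. The two conditions say that the form is symmetric and that $t^\sigma$ is adjoint to $t$. They are $\Q$-linear, and $\Tr_{L/\Q}(xy^\sigma)$ satisfies them, so they have a nonzero solution in $\Hom(B_s,B_s^\vee)$. This is an isogeny, since $B_s$ has no proper nonzero $\cO_L$-stable abelian subvariety.
\end{proof}

Set $A=B\times B^\vee$. The formulas
\begin{equation}\label{action}
\smat{g_{11}&g_{12}\\g_{21}&g_{22}}(x,y)=(g_{22}x+g_{21}\lambda^{-1}y,\ g_{11}y+g_{12}\lambda x),\qquad h(t)(x,y)=(t^{-1}x,t^\vee y)
\end{equation}
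define a ring homomorphism $M_2(K)\to\End(A_s)\otimes\Q$ and an action of $\cG(K)$ on $A_s$ by quasi-isogenies. The second formula already makes sense over $\cO$.

For $N$ prime to $p$, let $B_N$ be a copy of $B$, uniformized as $\C^d/Np^a\cO_L$. The natural maps $B_{NN'}\to B_N$ are the \'etale isogenies $[N']$. Let $\tB$ be the inverse limit, and define $B_N^\vee$, $\tB^\vee$, $A_N$ and $\tA=\tB\times\tB^\vee$ in the same way. Homomorphisms with denominators prime to $p$ induce morphisms of these schemes. We write $\cP$ for the pullback of the Poincar\'e bundle from $A_1$ to any scheme over it. On $A_N$, it is the pullback of the Poincar\'e bundle by $N^2\times1$.

The compatible systems of prime-to-$p$ torsion points form a copy of $\A_L$ inside $\tB(\cO)$. Those of the dual are unchanged by reduction, so we may denote them by $\lambda y$ with $y\in\A_L$. The Weil pairing $e(x,\lambda y)$ is symmetric, and $t^\sigma$ is adjoint to $t$ for it. Hence
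\begin{equation}\label{psi}
e(x,\lambda y)=\psi(\Tr(xy^\sigma))
\end{equation}
for a unique character $\psi$ of $\A$. As $\lambda$ is an isogeny, this $\psi$ meets the requirements of \S\ref{weil}, and we use it from now on.

\subsection{Cohomology via Gysin classes}\label{gysin}

Let $R$ be $\cO$ or $\cO/p^n$, and take all schemes over $R$. The only global functions on $\tA$ are constants. An automorphism $\gamma$ of the group scheme $\tA$ with $\gamma^*\cP\cong\cP$ therefore has a unique lift to $\cP$ that is the identity over the origin. We let it act on cohomology by $\gamma_*=(\gamma^{-1})^*$. Set
$$Y_\infty=\Spec\cO_{\tB,0}\times\tB^\vee,\qquad Y_0=\tB\times\Spec\cO_{\tB^\vee,0},$$
where the local rings are taken at the origin of the special fiber.

\begin{proposition}\label{cohP}
On each of $\tA$, $Y_\infty$ and $Y_0$, the cohomology of $\cP$ is concentrated in degree $d$. There is an isomorphism $\cS(R)\cong H^d(\tA,\cP)$, compatible with reduction, with the following properties.
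\begin{enumerate}
\item[a.] If $t\in L^\times$ is a unit at $p$, then $h(t)_*=t^{-\Phi}\omega(h(t))$.
\item[b.] For $y,z\in\A_L$, translation by $(z,\lambda y)$ has a lift to $\cP$ that acts as $\varrho(y,z)$.
\item[c.] The class of $\phi$ restricts to zero on $Y_\infty$ if $\phi(0)=0$, and on $Y_0$ if $\int\phi=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The derived direct image of the Poincar\'e bundle under the first projection is a line bundle on the zero section, placed in degree $d$; see \cite[\S13]{Mum} and, over a base, \cite[\S1]{Oda}. By flat base change, $R\pr_{1*}\cP$ on $B_N$ is a line bundle on the split \'etale subscheme $Z_N=B_N[N^2]$, in degree $d$. This gives the first assertion in the limit, using symmetry for $Y_0$. It also shows that
$$H^d_{Z_N\times B_N^\vee}(A_N,\cP)\xrightarrow{\ \sim\ }H^d(A_N,\cP),$$
and that the left side is killed by the ideal of $Z_N$.

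The subscheme $Z_N\times B_N^\vee$ is regularly embedded of codimension $d$. The classes with support on it that are killed by its ideal are the Gysin classes of the sections of $\cP\otimes\det\Lie B_N$ over it. There $\cP$ is trivial, with a trivialization determined by the rigidification along $B_N\times0$. Identify $\Lie B_N$ with $\Lie B_1$, and fix a basis of its determinant. We obtain an isomorphism between $H^d(A_N,\cP)$ and the $R$-valued functions on
$$Z_N=N^{-1}(\cO_L\otimes_{\cO_K}\hat\cO)\big/N(\cO_L\otimes_{\cO_K}\hat\cO).$$
Gysin classes commute with \'etale pullback, so the direct limit is $\cS(R)$. The same naturality gives part a, since $t$ acts on $\det\Lie B$ by $t^\Phi$.

Translation by $(z,0)$, lifted so as to respect the rigidification along $\tB\times0$, acts by $\phi(x)\mapsto\phi(x-z)$. Translation by $(0,\lambda y)$, lifted so as to respect the rigidification along $0\times\tB^\vee$, acts on the trivial bundle over $x\times\tB^\vee$ by a scalar. This scalar is the commutator of the two lifts, which is the Weil pairing $e(x,\lambda y)$; we take this as our sign convention for $e$. Part b now follows from \eqref{psi}.

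Restriction to $Y_\infty$ takes the stalk of $R^d\pr_{1*}\cP$ at $0$, so it is the map $\phi\mapsto\phi(0)\in R$. It is invariant under the above lifts of translations in the second factor. By symmetry, restriction to $Y_0$ is a linear form on $\cS(R)$ invariant under translations in the first factor. It is therefore a multiple of the integral.
\end{proof}

\subsection{Automorphisms modulo $p^n$}\label{auts}

The $p$-power torsion of $\tB(\C)$ is $(L\otimes\Q_p)/p^a(\cO_L\otimes\Z_p)$. Let $x_0$ be the class of $-1$, and enlarge $\cO$ so that $x_0\in\tB(\cO)$. This point is fixed by $\Delta$, and it reduces to $0$ because $B_s$ is supersingular. Let $P\subset\tA$ be the infinitesimal neighborhood of order $3d$ of the section $(x_0,0)$, and put $J=H^0(P,\cP)$.

\begin{proposition}\label{lift}
Let $R=\cO/p^n$. For all sufficiently large $m$, the formulas \eqref{action} lift to an action of $\tG_m$ on $(\tA,\cP)$ over $R$ that extends the action of $h(\Delta)$. The subgroup $\Gamma(m)$ acts trivially on $P$ and on $J$, and it acts on $H^d(\tA,\cP)=\cS(R)$ by $\omega$.
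\end{proposition}

\begin{proof}
By Drinfeld's rigidity lemma \cite[Lemma 1.1.3]{Kat}, homomorphisms between two abelian schemes over $R$ inject into those between their special fibers, with cokernel killed by a power $p^c$. Thus $p^cM_2(\cO_K)$ acts on $A$ over $R$, after increasing $c$. It follows that $\tG_m$ acts on $\tA$ for $m\ge c$.

For $b\in2p^c\cO_{K,(p)}$, the element $u(b)$ is a shear $(x,y)\mapsto(x,y+2\lambda'x)$ with $\lambda'^\vee=-\lambda'$. By biadditivity, it multiplies $\cP$ by the pullback from $\tB$ of
$$(1,\lambda')^*\cP^{\otimes2}\cong(1,\lambda')^*\cP\otimes(1,\lambda'^\vee)^*\cP\cong\cO_{\tB}.$$
The same holds for $u^-(b)$. By Lemma \ref{groups}a, the group $\Gamma(j)$ preserves $\cP$ for large $j$. The finite $R$-scheme $P$ is supported at the origin, so it is killed by a power of $p$. Hence $\Gamma(j)$ acts trivially on $P$ for large $j$, and it then acts on $J$ through a homomorphism to the abelian group $H^0(P,\cO_P)^\times$.

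Next let $\gamma\in\Gamma(j)$, and consider $\kappa=\omega(\gamma)^{-1}\gamma_*$. Conjugation by $\gamma$ takes a lift of a translation to a lift of its image under $\gamma$. By \eqref{normalize} and Proposition \ref{cohP}b, we therefore have $\kappa\varrho(\mathbf v)\kappa^{-1}=c_\gamma(\mathbf v)\varrho(\mathbf v)$ for a character $c_\gamma\colon\A_L^2\to R^\times$. Both $\gamma_*$ and $\omega(\gamma)$ commute with $h(-1)_*$, which conjugates $\varrho(\mathbf v)$ to $\varrho(-\mathbf v)$. So $c_\gamma^2=1$, and $c_\gamma=1$ because $\A_L^2$ is divisible.

Now $\kappa$ commutes with multiplication by all characters of $\A_L$. By finite Fourier inversion, it commutes with multiplication by all locally constant functions, so it is itself multiplication by a function. As it also commutes with translations, it is a scalar. Thus $\gamma\mapsto\kappa$ is a character of $\Gamma(j)$. By Lemma \ref{groups}b, both this character and the action on $J$ are trivial on $\Gamma(4j+2)$.
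\end{proof}

\section{The theta symbol}\label{symbol}

We now construct the modular symbol. The construction in \S\ref{construct} takes place modulo $p^n$, but its restriction to the torus lifts to $\cO$. We evaluate this restriction over $\C$ in \S\ref{poles}.

\subsection{The symbol}\label{construct}

Let $X_m\subset\mathbb P^1(K)$ be the union of the two distinct orbits $\Gamma(m)\infty$ and $\Gamma(m)0$. It is stable under $\Gamma_m$, and $\tG_m$ acts on it through its map to $\Gamma_m$. Let $D_m\subset\Z[X_m]$ be the divisors of degree zero, and write $\{0,\infty\}$ for $(\infty)-(0)$. We identify $\Delta$ with $h(\Delta)$.

Choose nonzero $\partial_\tau\in\Lie B$ on which $\cO_L$ acts by $\tau$, for each $\tau\in\Phi$. Their product is an invariant differential operator $\partial$ on $\tB$. Using the rigidification of $\cP$ along $\tB\times0$, define
$$\delta\colon J\to R,\qquad\delta(s)=\bigl(\partial^3(s|_{\tB\times0})\bigr)(x_0).$$
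For $t\in\Delta$, we have $\delta\circ h(t)_*=t^{3\Phi}\delta$.

Fix $n$, take $m$ as in Proposition \ref{lift}, and work over $R=\cO/p^n$. By \eqref{action}, the stabilizers of $\infty$ and $0$ in $\tG_m$ preserve $Y_\infty$ and $Y_0$, respectively. We may thus define $Y_x$ for all $x\in X_m$ by the rule $Y_{\gamma x}=\gamma Y_x$. Each $Y_x$ contains $P$.

For a scheme $Y$ over $A_1$, let $C(Y)$ be the complex of global sections of the Godement resolution of $\cP$ on $Y$. It is strictly functorial, so
$$\mathcal C=\mathrm{Cone}\Bigl(C(\tA)\to\prod_{x\in X_m}C(Y_x)\Bigr)$$
is a complex of $\tG_m$-modules. Sending a family $(s_x)$ to the map $(x)-(x')\mapsto s_x|_P-s_{x'}|_P$ kills the image of $C(\tA)$. This gives an equivariant map $\mathcal C\to\Hom(D_m,C(P))$. Its target is quasi-isomorphic to $\Hom(D_m,J)$, since $P$ is affine and $D_m$ is a free abelian group.

By Proposition \ref{cohP}, the complex $\mathcal C$ has no cohomology below degree $d-1$, and
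$$H^{d-1}(\mathcal C)=\ker\Bigl(\cS(R)\to\prod_xH^d(Y_x,\cP)\Bigr).$$
This kernel contains the image of $\cS^0$, by Propositions \ref{cohP}c and \ref{lift}. Twist all of the actions by the character $(g,t)\mapsto t^{-3\Phi}$. Then $\delta$ becomes invariant, and by \eqref{chi} the action on $\cS(R)$ becomes $\omega_\chi$. We obtain a morphism
\begin{equation}\label{derived}
(\cS^0\otimes_\cO R)[1-d]\to\mathcal C\to\Hom(D_m,J)\xrightarrow{\ \delta\ }\Hom(D_m,R)
\end{equation}
in the derived category of $\tG_m$-modules. Its adjoint induces a map on homology
$$\Theta_n\colon H_{d-1}(\tG_m,D_m\otimes\cS^0/p^n)\to\cO/p^n,$$
which we call the \emph{theta symbol}.

The same construction can be made over $R=\cO$, with the group $\Delta$ and only the two cusps $0$ and $\infty$. It gives
$$\Theta\colon H_{d-1}(\Delta,\cS^0)\to\cO.$$
Every step is compatible with reduction and with forgetting cusps, so
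\begin{equation}\label{compat}
\Theta_n(\{0,\infty\}\otimes z)=\Theta(z)\bmod p^n\qquad\text{for all }z\in H_{d-1}(\Delta,\cS^0).
\end{equation}

\subsection{Periods via poles}\label{poles}

The group $\Delta\cap\cO_L^\times$ is free abelian of rank $d-1$. Fix an orientation of it, so that each subgroup $E$ of finite index has a fundamental class $[E]\in H_{d-1}(E,\Z)$.

\begin{proposition}\label{period}
There is a constant $\Omega\in\C^\times$ such that, for every $\phi\in\cS^0$ and every such $E$ fixing $\phi$,
$$\Theta([E]\otimes\phi)=\Omega\sum_{t\in\Delta/E}\phi(t)\,t^{-4\Phi}.$$
\end{proposition}

The sum converges absolutely, as $|t^{-4\Phi}|=\mathrm N_{L/\Q}(t)^{-2}$.

\begin{proof}
In this proof, a ``constant'' is a nonzero number independent of $\phi$ and $E$.

\emph{Step 1: a class on $B$.} Choose $N$ such that $\phi$ is a function on $Z_N$, and put $Z=Z_N-\{0\}$. Set $Y'_\infty=(B_N-Z)\times B_N^\vee$, and define $Y'_0$ symmetrically. These open subschemes of $A_N$ are $E$-stable. By the proof of Proposition \ref{cohP}, the maps $Y_\infty\to Y'_\infty$ and $Y_0\to Y'_0$ are isomorphisms on the cohomology of $\cP$. So $\phi$ is an $E$-invariant class in the lowest cohomology group of
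$$\mathcal C'=\mathrm{Cone}\bigl(C(A_N)\to C(Y'_\infty)\oplus C(Y'_0)\bigr),$$
and it defines an element of $H^{d-1}(E,\mathcal C')$. Take the difference of the two components, and restrict it to $(B_N-Z)\times0\subset Y'_\infty\cap Y'_0$. This yields a class in equivariant cohomology
$$c_\phi\in H^{d-1}_E(B_N-Z,\cO_{B_N}).$$
By construction, and up to a fixed sign, $\Theta([E]\otimes\phi)$ is the value on $[E]$ of the restriction of $\partial^3c_\phi$ to $x_0$.

The residue of $c_\phi$ lies in $H^d_{Z,E}(B_N,\cO_{B_N})=H^d_Z(B_N,\cO_{B_N})^E$, the equality holding because local cohomology vanishes below degree $d$. To compute it, represent $\phi$ by a cocycle $s\in C^d(A_N)$ with primitives $s_\infty$ and $s_0$ on the two open sets. The pair $(s,s_\infty)$ is the unique lift of $\phi$ to a class supported on $Z\times B_N^\vee$, namely its Gysin class. On $Y'_0$, this pair is cohomologous to $(0,s_\infty-s_0)$. Restricting to $B_N\times0$, we see that over $\C$ the residue of $c_\phi$ at $x\in Z$ is a constant times $\phi(x)$ times the Cauchy class $1/\prod_j(z_j-x_j)$.

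\emph{Step 2: a differential form with the same poles.} Let $\mathcal Y=\{y\in\R_{>0}^d:\prod y_j=1\}$. A unit $\epsilon\in E$ acts on $\C^d\times\mathcal Y$ by $(z_j,y_j)\mapsto(\epsilon_jz_j,|\epsilon_j|^{-2}y_j)$, and $\mathcal Y/E$ is a compact torus. The equivariant cohomology of the sheaf of holomorphic functions on an $E$-stable open subset of $B_N(\C)$ is computed on its product with $\mathcal Y$. The complex consists of the $E$-invariant smooth forms in the $d\bar z_j$ and $dy_j$, with differential $\mathsf d=\bar\partial+d_y$.

On $(\C^d-0)\times\mathcal Y$, consider the Cauchy--Fantappi\`e form
$$\beta=\sum_{j=1}^d(-1)^{j-1}w_j\,\mathsf dw_1\wedge\dots\wedge\widehat{\mathsf dw_j}\wedge\dots\wedge\mathsf dw_d,\qquad w_j=\frac{y_j\bar z_j}{\sum_iy_i|z_i|^2}.$$
It is closed because $\sum z_j\,\mathsf dw_j=0$, and it is $E$-invariant because $\epsilon^\Phi=1$. On the slice $y=(1,\dots,1)$ it is the Bochner--Martinelli form, whose residue is a constant times the Cauchy class \cite[Chapter 5, \S1]{GH}.

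The operator $\partial$ is a constant times $\partial^d/\partial z_1\cdots\partial z_d$. By homogeneity, the coefficients of $\partial^2\beta$ and their derivatives are $O(|z|^{-3d})$ at infinity, locally uniformly in $y$. A lattice in $\C^d$ has rank $2d$, so
$$\beta_\phi(z)=\sum_{x\in N^{-1}p^a\cO_L}\phi(x)\,(\partial^2\beta)(z-x)$$
converges to a closed $E$-invariant form on $(B_N(\C)-Z)\times\mathcal Y$. A constant multiple of $\beta_\phi$ has the same residue as $\partial^2c_\phi$, and the difference of the two classes then extends to $B_N(\C)$. The Dolbeault cohomology of a complex torus is computed by translation-invariant forms. The same follows for its equivariant cohomology, which $\partial$ therefore annihilates. Hence $\partial^3c_\phi$ is represented by a constant times $\partial\beta_\phi$.

\emph{Step 3: integration.} Represent $x_0$ by $-x_1$, where $x_1\in N\cO_L$ and $x_1\equiv1\bmod p^a$. The map $x\mapsto t=x_1+x$ preserves the values of $\phi$, and its image is a subset of $\Delta$ containing all $t\in\Delta$ with $\phi(t)\neq0$. Unfolding gives
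$$\int_{\mathcal Y/E}(\partial\beta_\phi)(x_0)=\sum_{t\in\Delta/E}\phi(t)\int_{\mathcal Y}(\partial^3\beta)(-t).$$
If all $z_j$ are nonzero, the functions $w_jz_j$ map $\mathcal Y$ diffeomorphically onto the open standard simplex. The form $\beta(z)$ becomes $(z_1\cdots z_d)^{-1}$ times the standard volume form. Similarly, $(\partial^3\beta)(z)$ becomes $(z_1\cdots z_d)^{-4}$ times a fixed polynomial form, which justifies the unfolding. Its integral is a constant times
$$\frac{\partial^{3d}}{\partial z_1^3\cdots\partial z_d^3}(z_1\cdots z_d)^{-1}=(-6)^d(z_1\cdots z_d)^{-4}.$$
Setting $z=-t$ proves the proposition.
\end{proof}

\section{Hecke eigenvalues for $\GL_2$}\label{hecke}

In \S\ref{transfer}, we integrate the theta symbol over the norm one torus and express its periods through Whittaker functions. In \S\ref{cusps}, we check that the cusps do not see $\bar\rho$. The main theorems follow in \S\ref{proofs}.

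\subsection{Transfer of the symbol to $\GL_2$}\label{transfer}

Let $U\subset G$ be compact open, and let $\Delta_K$ act on $G/U$ through $\diag(\Delta_K,1)$. Every stabilizer has finite index in $\Delta_K\cap\cO_K^\times\cong\Z^{r-1}$, which we orient. Thus $H_{r-1}(\Delta_K,\Z[G/U])$ has a basis consisting of one fundamental class for each orbit. We identify it with the group $\cF_U$ of $\Delta_K$-invariant functions $G/U\to\Z$ supported on finitely many orbits. Under this identification, pullback and pushforward between levels, and hence Hecke operators, act on $f$ as they do on the formal sum $\sum f(g)[gU]$. Each $f\in\cF_U$ gives a class
$$z_f=\{0,\infty\}\otimes f\ \in\ M_{m,n}(U):=H_{r-1}\bigl(\Gamma_m,D_m\otimes(\Z/p^n)[G/U]\bigr).$$

\begin{proposition}\label{realize}
Let $W\in\cW$ be fixed by $U$. Suppose that $W$ lies in the $\cO[1/p]$-span of the translates of the $W_\phi$ with $\phi\in\cS^0$. Then there is an integer $k$ such that
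$$I(f)=p^k\,\Omega\int_Gf(g)W(g)\,dg$$
converges absolutely and lies in $\cO$ for all $f\in\cF_U$. For each $n$ and all sufficiently large $m$, there is a homomorphism $\theta\colon M_{m,n}(U)\to\cO/p^n$ with $\theta(z_f)=I(f)\bmod p^n$ for all $f$.
\end{proposition}

\begin{proof}
Using pullback and pushforward, we see that the assertion does not depend on the subgroup $U$ fixing $W$. It is also stable under translation and $\cO[1/p]$-linear combination. We may therefore suppose that $W=W_\phi$ with $\phi\in\cS^0$, and that $U\subset G^+$ is the image of a compact open subgroup $\cU\subset\cG(\A)$ fixing $\phi$.

Write $\Lambda=\Z/p^n$. Let $\Gamma_m^+=\Gamma_m\cap G^+$, and let $\Delta^1$ be the norm one subgroup of $\Delta$. Lemma \ref{groups}c gives a central extension
\begin{equation}\label{ext}
1\to\Delta^1\to\tG_m\to\Gamma_m^+\to1.
\end{equation}
The stabilizer in $\Delta^1$ of every point of $\mathcal X=\cG(\A)/\cU$ is the group $\Delta^1\cap\cU$ of relative units, which is free abelian of rank $r$. Hence $H_q(\Delta^1,\Lambda[\mathcal X])$ vanishes for $q>r$ and equals $\Lambda[\Delta^1\backslash\mathcal X]$ for $q=r$. The map $\Delta^1\backslash\mathcal X\to G^+/U$ has finite fibers, by finiteness of class numbers for the norm one torus. Consider the composite
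\begin{align*}
M_{m,n}(U)&\to H_{r-1}(\Gamma_m^+,D_m\otimes\Lambda[G^+/U])\to H_{r-1}(\Gamma_m^+,D_m\otimes\Lambda[\Delta^1\backslash\mathcal X])\\
&\to H_{d-1}(\tG_m,D_m\otimes\Lambda[\mathcal X])\to H_{d-1}(\tG_m,D_m\otimes\cS^0/p^n)\xrightarrow{\ \Theta_n\ }\cO/p^n.
\end{align*}
The first map is projection to the summand $\Lambda[\Gamma_mG^+/U]$, followed by Shapiro's isomorphism. The second is pullback. The third is the edge map from the top row of the Hochschild--Serre spectral sequence of \eqref{ext}. The fourth is induced by $x\mapsto\omega_\chi(x)\phi$.

To follow $z_f$ through these maps, apply the same construction to $1\to\Delta^1\to\Delta\to\Nm\Delta\to1$. The first two maps restrict $f$ to $G^+$ and pull it back to $\Delta^1\backslash\mathcal X$. For compatible orientations, the edge map takes the fundamental class of an orbit to the fundamental class of its preimage in $\mathcal X$. Write $E_x$ for the stabilizer of $x\in\mathcal X$ in $\Delta$. By \eqref{compat}, the image of $z_f$ is the reduction of the finite sum
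$$\sum_{x\in\Delta\backslash\mathcal X}f(x)\,\Theta\bigl([E_x]\otimes\omega_\chi(x)\phi\bigr)\in\cO.$$
By Proposition \ref{period} and \eqref{chi}, this sum equals
$$\Omega\sum_{x\in\Delta\backslash\mathcal X}f(x)\sum_{t\in\Delta/E_x}\bigl(\omega_\chi(h(t)x)\phi\bigr)(1)=\Omega\sum_{x\in\mathcal X}f(x)\bigl(\omega_\chi(x)\phi\bigr)(1),$$
and the series converge absolutely. Summing first over the fibers of $\mathcal X\to G^+/U$, we get $\Omega\int_GfW_\phi$ times a positive rational number depending only on $\cU$. A suitable multiple of the composite is the required $\theta$.
\end{proof}

\subsection{The contribution of the cusps}\label{cusps}

From here on, $U=U_1(\fn)$.

\begin{lemma}\label{eis}
For each $m\geq1$, there is a $T_0\in\T$ with $a_\rho(T_0)\in\cO^\times$ that acts nilpotently on $H_{r-1}(\Gamma_m,\Z[X_m]\otimes(\Z/p^n)[G/U])$ for every $n$.
\end{lemma}

\begin{proof}
Choose $m'\ge m$ with $1+p^{m'}\cO_{K,(p)}\subset\Delta_K$. Let $K'$ be the compositum of the ray class field modulo $\fn p^{m'}$ and the field cut out by $\det\bar\rho$. The restriction of $\bar\rho$ to $G_{K'}$ is semisimple, and it is nontrivial because $K'/K$ is abelian. Its image thus contains an element that is not unipotent, and this element has trace different from $2$. By Chebotarev's theorem, there is a prime $v=(\alpha)$ with $\alpha\equiv1\bmod\fn p^{m'}$ and $\operatorname{tr}\bar\rho(\Frob_v)\ne2$. Put $T_0=T_v-q_v-1$. As $q_v\equiv1\bmod p$, the element $a_\rho(T_0)$ is a unit.

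By d\'evissage and Shapiro's lemma, it suffices to consider the homology of the stabilizers of $\infty$ and $0$ with coefficients in $M=\F_p[G/U]$. The two cases are symmetric. The stabilizer of $\infty$ is $\mathsf N\rtimes\mathsf Z$, where $\mathsf N=u(p^m\cO_{K,(p)})$ and $\mathsf Z$ is the diagonal subgroup of $\Gamma_m$.

The group $\mathsf N$ is dense in $u(\A)$, so its coinvariants are $M_{\mathsf N}=\F_p[u(\A)\backslash G/U]$. Any finitely generated $\mathsf N$-submodule of $\ker(M\to M_{\mathsf N})$ is killed by averaging over some compact open subgroup of $u(\A)$. That subgroup has pro-order prime to $p$, and the average is given on the submodule by an element of $\F_p[\mathsf N]$ of augmentation $1$. Such an element acts as the identity on homology. So the kernel has no homology, and
$$H_q(\mathsf N,M)={\textstyle\bigwedge^q}(\mathsf N/p)\otimes M_{\mathsf N}.$$

By the Iwasawa decomposition, $T_v$ acts on $M_{\mathsf N}$ as left translation by $q_v[\diag(\varpi_v,1)]+[\diag(1,\varpi_v)]$. We may replace $\varpi_v$ by the global element $\alpha$, which is a unit away from $v$ and is congruent to $1$ modulo $\fn$. The matrices $\diag(\alpha,1)$ and $\diag(1,\alpha)$ lie in the abelian group $\mathsf Z$ and act trivially on $\mathsf N/p$. Hence $T_v$ acts as $q_v+1$ on each $H_i(\mathsf Z,H_q(\mathsf N,M))$. The Hochschild--Serre spectral sequence completes the proof.
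\end{proof}

\subsection{Modularity}\label{proofs}

\begin{proposition}\label{key}
Let $\rho$ be as in \eqref{special}, and let $a$ be as in \S\ref{levels}. There is an integer $c$ with the following property. For each $n\geq c$ and all sufficiently large $m$, every $T\in\T$ that annihilates $H^r(U_1(\fn)U_{p,m},\Z/p^n)$ satisfies $a_\rho(T)\equiv0\bmod p^{n-c}$.
\end{proposition}

\begin{proof}
The span in Proposition \ref{realize} consists of functions with values in $\cO[1/p]$. By Lemma \ref{S0}, it is therefore a $G$-stable $\cO[1/p]$-structure on $\cW$, and we may scale $W^{\mathrm{new}}$ to lie in it. Let $I$ and $\theta$ be attached to $W^{\mathrm{new}}$. Proposition \ref{JL} gives $I(Tf)=a_\rho(T)I(f)$ for $T\in\T$.

Take $f$ to be the characteristic function of $\diag(\A^\times,1)U$. It lies in $\cF_U$ by finiteness of ray class groups, and $I(f)\ne0$ by \eqref{euler}. Choose $c$ such that $I(f)$ divides $p^c$.

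Put $M=(\Z/p^n)[G/U]$. The sequence $0\to D_m\to\Z[X_m]\to\Z\to0$ gives an exact sequence of $\T$-modules
$$H_r(\Gamma_m,M)\to M_{m,n}(U)\to H_{r-1}(\Gamma_m,\Z[X_m]\otimes M).$$
By Lemma \ref{eis}, the class $T_0^iz_f$ comes from $H_r(\Gamma_m,M)$ for some $i$. An operator $T$ as in the statement annihilates this group by duality. Therefore
$$0=\theta(TT_0^iz_f)=a_\rho(T)\,a_\rho(T_0)^i\,I(f)\bmod p^n,$$
and the result follows because $a_\rho(T_0)$ is a unit.
\end{proof}

We now drop the assumption that $\rho$ has the form \eqref{special}.

\begin{theorem}\label{promod}
Let $K$ satisfy \eqref{H}, let $L/K$ be quadratic, and let $\mu\colon G_L\to\overline\Z_p^\times$ be a continuous character ramified at finitely many places. Suppose that $\rho=\Ind\mu$ is residually irreducible, and let $\fn$ be its prime-to-$p$ Artin conductor. For every $j\ge1$, there exist $U_p$ and $n$ such that $a_\rho\bmod p^j$ factors through the image of $\T$ in $\End H^r(U_1(\fn)U_p,\Z/p^n)$.
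\end{theorem}

\begin{proof}
Let $\mathfrak f$ be the prime-to-$p$ conductor of $\mu$. The ray class group of $L$ modulo $\mathfrak fp^\infty$ is the product of a finite group and a group $\Pi\cong\Z_p^s$. The inertia groups away from $p$ lie in the finite factor. Write $\mu=\varepsilon\xi\nu_0\mu_1$, where $\nu_0$ is a character of the finite factor and $\mu_1$ is a character of $\Pi$. For each character $\nu_1$ of $\Pi$ of finite order, $\Ind(\varepsilon\xi\nu_0\nu_1)$ has the form \eqref{special}, with the same reduction and the same $\fn$ as $\rho$.

Let $\cO_0$ be the ring of integers of a finite extension of $\Q_p$ containing the values of $\xi$, $\nu_0$ and $\mu_1$. Replacing $\mu_1$ by the universal character of $\Pi$ gives a homomorphism $\T\to\cO_0[[\Pi]]$ that specializes to all of these eigensystems. The kernels of the maps $\nu_1\bmod p^{j'}$ on $\cO_0[[\Pi]]$ are open ideals with zero intersection. By compactness, the kernel of $\mu_1\bmod p^j$ contains the intersection of finitely many of them. Apply Proposition \ref{key} to the finitely many characters $\nu_0\nu_1$ involved, choosing first a common $a$, then a large $n$, and then a large $m$. The theorem holds with $U_p=U_{p,m}$.
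\end{proof}

\begin{theorem}\label{serre}
Let $K$ satisfy \eqref{H}, and let $\bar\rho=\Ind_{G_L}^{G_K}\bar\mu\colon G_K\to\GL_2(\Fb)$ be dihedral. Let $\fn$ be the prime-to-$p$ part of the product of the discriminant of $L/K$ and the norm of the conductor of $\bar\mu$. Then there are an irreducible $\Fb$-representation $V$ of $\GL_2(\cO_K/p)$ and a nonzero class in
$$H^r\bigl(U_1(\fn)\GL_2(\cO_K\otimes\Z_p),V\bigr)$$
on which $\T$ acts through $a_{\bar\rho}$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{promod} with $j=1$ to the Teichm\"uller lift of $\bar\mu$. The maximal ideal $\mathfrak m=\ker a_{\bar\rho}$ then lies in the support of a finite module $H^r(U_1(\fn)U_p,\Z/p^n)$. By d\'evissage, it lies in the support of $H^r(U_1(\fn)U_p,\F_p)$, so $a_{\bar\rho}$ occurs in $H^r(U_1(\fn)U_p,\Fb)$. By Shapiro's lemma, the latter group is the cohomology at level $\GL_2(\cO_K\otimes\Z_p)$ of a finite-dimensional induced representation. Generalized eigenspaces are exact, so $a_{\bar\rho}$ occurs in $H^r$ for one of its Jordan--H\"older factors $V$. The kernel of reduction modulo $p$ is a normal pro-$p$ subgroup, and so it acts trivially on $V$.
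\end{proof}

\begin{remark}
For odd $p$, the image of $\bar\rho$ has order prime to $p$, and $\fn$ is the prime-to-$p$ Artin conductor of $\bar\rho$. This is the level that Serre's recipe predicts.
\end{remark}

\begin{remark}
Let $F$ be an arbitrary number field. Its compositum with any imaginary quadratic field in which $p$ does not split satisfies \eqref{H}. A dihedral representation of $G_F$ stays irreducible over all but finitely many of these composita, and Theorem \ref{serre} shows that it is modular over each of those.
\end{remark}

\end{document}
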